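# There is no generic von Neumann algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is no enforceable II₁ factor, answering a question of Goldbring. We also prove that every isomorphism class of von Neumann algebras is meagre in the Effros–Maréchal topology, answering a question of Sasyk and Törnquist. The final counting step resembles Shelah's coding argument against limit models. The main new tool is a rigidity theorem for approximate representations of certain Kazhdan groups, valid in every von Neumann algebra.

## 1. Introduction

We consider two Polish spaces of von Neumann algebras.

- $\mathfrak X$ is the space of tracial states on the universal unital C\*-algebra generated by a sequence of contractions. A point $\tau$ represents its GNS von Neumann algebra $M_\tau$.
- $\mathrm{vN}$ is the space of von Neumann algebras on $\ell^2$, with the Effros–Maréchal topology.

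In Goldbring's game [Go1], two players build a tracial von Neumann algebra by alternately imposing finitely many open conditions on the moments of its generators. This is the Banach–Mazur game on $\mathfrak X$. An algebra is *enforceable* if the second player can force the result to be isomorphic to it. Whether an enforceable II₁ factor exists is [Go2, Question 3.18]. In [Go3] it is called one of the most interesting open problems in the model theory of operator algebras. Whether all isomorphism classes in $\mathrm{vN}$ are meagre is Problem 1 of Sasyk and Törnquist [ST].

**Previous results.** A positive answer to the Connes embedding problem is equivalent to genericity of the injective III₁ factor in $\mathrm{vN}$ (Haagerup–Winsløw [HW2]). It is also equivalent to enforceability of the hyperfinite II₁ factor [Go1]. Thus MIP\* = RE [JNVWY] excludes these two candidates. Using Lin's theorem MIP$^{\rm co}$ = coRE [Lin], Arulseelan and Manzoor [AM] showed that no locally universal tracial algebra has a computable presentation. Hence no computably presented factor is enforceable. For groups, it is known that no enforceable object exists; see [GKL].

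The results on von Neumann algebras exclude particular candidates. We exclude all of them.

**Theorem A.**

1. *For every separable tracial von Neumann algebra $N$, the set of $\tau\in\mathfrak X$ such that $M_\tau$ has a trace-preserving embedding into $N$ is meagre.*
2. *For every von Neumann algebra $N$ with separable predual, the set of $M\in\mathrm{vN}$ that embed into $N$ with a normal conditional expectation is meagre.*

*In particular, every isomorphism class in either space is meagre.*

Either player can steer the game away from a given meagre set. This gives the first assertion below. The second then follows from the dichotomy theorem of [Go1].

**Corollary.** *There is no enforceable II₁ factor. Every enforceable property is shared by continuum many non-isomorphic separable II₁ factors.*

**Method.** Shelah's limit models [Sh] are also models whose isomorphism type can be forced in a game. To rule them out [Sh, §2], he lets the opponent write information into the model so that it can be read from a few parameters. The obstacle is "fakers", which only imitate the intended parameters. He arranges that each faker is either exposed or gives the same reading. A single model then has too few readings to match the opponent's choices.

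Our final counting step is analogous, with finite tuples as parameters. The opponent can impose group relations only approximately, so our fakers are approximate representations. Theorem B below shows that every sufficiently accurate faker determines infinitely many bits, and that none of these bits changes under a small perturbation. Countably many readings therefore account for a separable algebra. Recursive inseparability, used much as for groups, lets the opponent avoid each of them. We use neither MIP\* = RE nor MIP$^{\rm co}$ = coRE.

## 2. The rigidity theorem

### Rings and groups

Let $R=\mathbb F_2\langle a_1,\dots,a_k\rangle$ be the free algebra, and put $a_0=1$. Let $R_n$ be the space of polynomials of degree at most $n$, with $R_{-1}=0$. Fix a nonzero algebra $A=R/I$, where the ideal $I$ is generated by a finite set $\mathcal F$ of nonconstant polynomials. Define
$$I_0=0,\qquad I_{n+1}=I_n+\sum_{l\ge1} a_lI_n+\sum_{f\in\mathcal F}fR_{n+1-\deg f},$$
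omitting terms with negative index. Then $I_n\subset R_n$ and $\bigcup_n I_n=I$.

For an integer $d$ chosen below, put $V=R^d$, $V_n=R_n^d$ and $H=\mathrm{GL}_d(R)$. Let $H_1$ be the stabilizer of $e_1$. By Cohn [Coh], $\mathrm{GL}_m(R)=\mathrm{EL}_m(R)$ for all $m$. So $H$ and $H_1\cong R^{d-1}\rtimes \mathrm{EL}_{d-1}(R)$ are generated, respectively, by
$$S_H=\{E_{pq}(a_l):p\ne q,\ 0\le l\le k\},\qquad S_1=\{E_{pq}(a_l)\in S_H:q\ne1\}.$$

For a finitely generated ring $B$ and $m\geq3$, the group $\mathrm{EL}_m(B)$ has property (T), with Kazhdan constant at least $c_B/\sqrt m$ for the elementary generators [EJ, Theorem 1.1 and §6]. Together with Kassabov's relative property (T) [Ka], this gives property (T) for $B^m\rtimes\mathrm{EL}_m(B)$, for both rows and columns.

Write $P_\Gamma$ for the projection onto the $\Gamma$-fixed vectors of a unitary representation.

**Lemma 1.** *For large $d$, the following holds for $(\Gamma,\Sigma)=(H,S_H)$ and $(H_1,S_1)$. Let $\xi$ be the average of a finite family of vectors of norm $a$. Suppose each $s\in\Sigma$ moves at most a fraction $2/(d-2)$ of them. Then $\|\xi-P_\Gamma\xi\|\le a/100$.*

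*Proof.* We have $\|s\xi-\xi\|\le4a/(d-2)$, so it suffices to prove
$$\|\xi-P_\Gamma\xi\|=O(\sqrt d)\max_{s\in\Sigma}\|s\xi-\xi\|.$$
For $H$, and for the subgroup $\mathrm{EL}_{d-1}(R)$ of $H_1$, this is the cited bound. Each $E_{1q}(R)$ lies in a copy of $R^3\rtimes\mathrm{EL}_3(R)$ generated by elements of $S_1$, so it satisfies the bound with $O(1)$. These $d-1$ subgroups commute, so their product satisfies it with $O(\sqrt d)$. Every element of $H_1$ is a product of an element of $R^{d-1}$ and an element of $\mathrm{EL}_{d-1}(R)$. Finally, $P_{H_1}\xi$ lies in the closed convex hull of $H_1\xi$. ∎

Fix such a $d$. From now on, $C$ denotes constants depending only on $d$ and the presentation of $A$.

Let $G\subset\mathrm{GL}_{d+4}(A)$ consist of all matrices
$$\begin{pmatrix}h&*&v\\0&g&*\\0&0&1\end{pmatrix},\qquad h\in\mathrm{EL}_d(A),\quad g\in\mathrm{EL}_3(A).$$
Let $K$ be the normal subgroup defined by $h=1$; compare [Cor]. The corner $v\in A^d$ is central in $K$. The quotient $K/A^d$ is a product of $d+1$ subgroups of the form $A^3\rtimes\mathrm{EL}_3(A)$, so it has property (T). Since $K$ is perfect, it has property (T) by [BHV, Theorem 1.7.11]. Hence so does $G$.

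Let $S$ be the set of symbols $E_{pq}(a_l)$ allowed by this block pattern. They represent involutions generating $G$. Write $S=S_H\sqcup S_K$; then $S_K$ generates $K$. A *relator* is a word in $S$ that is trivial in $G$. Enumerate the relators as $w_1,w_2,\dots$.

### Statement

A *symmetry* is a self-adjoint unitary. A *pair* $(\varphi,u)$ in a von Neumann algebra $M$ consists of a normal state and a tuple of symmetries $(u_s)_{s\in S}$. Write $u_0$ for the entry indexed by $E_{1,d+4}(1)$, which corresponds to $e_1\in A^d$. Put $\|x\|_\varphi=\varphi(x^*x)^{1/2}$ and
$$D=\sum_{t\geq1} 2^{-t}|w_t(u)-1|^2,\qquad \operatorname{def}(\varphi,u)=\varphi(D)+\sum_{s\in S}\|\varphi\circ\operatorname{Ad}u_s-\varphi\|.$$
A representation $\rho:V_n\to U(M)$ of the additive group $V_n$ is *$\varepsilon$-adapted* to $(\varphi,u)$ if
$$\|\rho(e_1)-u_0\|_\varphi\le\varepsilon,\qquad \|\rho(sv)-u_s\rho(v)u_s\|_\varphi\le\varepsilon\quad(s\in S_H,\ v\in V_{n-1}).$$

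**Theorem B.** *For every $\varepsilon>0$ there are $\delta,\eta>0$ such that the following hold in all von Neumann algebras.*

1. *If $\operatorname{def}(\varphi,u)<\delta$, then for every $n\geq1$ there is an $\varepsilon$-adapted representation $\rho$ of $V_n$ with $\|\rho(v)-1\|_\varphi\le\varepsilon$ for all $v\in V_n\cap I^{\oplus d}$.*
2. *For every $\ell$ there is $n>\ell$ with the following property. Suppose $\operatorname{def}(\varphi,u)\le\eta$ and $\max_s\|u_s-\tilde u_s\|_\varphi\le\eta$. If representations $\rho,\tilde\rho$ of $V_n$ are $\eta$-adapted to $(\varphi,u)$ and $(\varphi,\tilde u)$ respectively, then $\|\rho(v)-\tilde\rho(v)\|_\varphi\le\varepsilon$ for all $v\in V_\ell$.*

The essential point is that $\delta$ and $\eta$ do not depend on $n$ or $\ell$.

### Three analytic tools

In a tracial algebra with a tuple $u$ of symmetries, put $\partial(x)^2=\sum_s\|[u_s,x]\|_2^2$. A POVM is a finite family of positive operators with sum $1$.

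**(V1) Joint distribution** [Con, §1]. For self-adjoint $f,g$ in a tracial algebra, there is a measure $\nu$ on the product of their spectra with $\|\phi(f)-\psi(g)\|_2^2=\int|\phi(x)-\psi(y)|^2d\nu$ for bounded Borel $\phi,\psi$. We use three consequences.

- Lipschitz functional calculus is Lipschitz for $\|\cdot\|_2$.
- If $0\le f\le1$, $q$ is a projection and $t\in[\frac14,\frac34]$, then $\|1_{(t,1]}(f)-q\|_2\le4\|f-q\|_2$.
- If $0\le f\le1$ and $0<a<b\le1$, then some $t\in[a,b]$ satisfies
$$\partial(1_{(t,1]}(f))^2\le \frac{C\,\partial(f)\|f\|_2}{a(b-a)}.$$
This follows from $\int_a^b|1_{x>t}-1_{y>t}|\,dt\le|x-y|(x+y)/a$ and Cauchy–Schwarz.

**(V2) Orthogonalization** [dlS, Theorem 1.2]. If a POVM $(c_\chi)$ in $M$ satisfies $\sum\varphi(c_\chi^2)>1-\varepsilon$, then there is a partition of unity into projections $p_\chi\in M$ with $\sum\|c_\chi-p_\chi\|_\varphi^2<9\varepsilon$.

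**(V3) Passage to the core** [MS, §1]. Given $(M,\varphi)$, the semifinite core $(c(M),\tau)\supset M$ contains a projection $e$ with $\tau(ex)=\varphi(x)$ for $x\in M$. For every unitary $w\in M$, it satisfies $\|[w,e]\|_2^2\le2\|\varphi\circ\operatorname{Ad}w-\varphi\|^{1/2}$.

## 3. Self-correction in an abelian algebra

Let $H$ act by trace-preserving automorphisms on an abelian tracial algebra $\mathcal Z$. Write $\oplus$ for the symmetric difference of projections.

For an $H_1$-fixed projection $x$, put $x_{he_1}=hx$ for $h\in H$, and
$$\Delta(x)=x_{e_1}\oplus x_{e_2}\oplus x_{e_1+e_2}.$$
Let $\mathcal G$ be the set of $H_1$-fixed projections with $\Delta(x)=0$. It is closed under $\oplus$ and under multiplication by $H$-fixed projections. Call a pair $(he_1,he_2)$ a *frame*.

The next proof uses the majority decoding of Blum, Luby and Rubinfeld [BLR].

**Lemma 2.** *For every $H_1$-fixed projection $x$ there is $x^\circ\in\mathcal G$ with $\tau(x\oplus x^\circ)\le44\,\tau(\Delta(x))$.*

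*Proof.* Put $\varepsilon=\tau(\Delta(x))$. We change $x$ on a projection of trace at most $22\varepsilon$ and obtain an $H_1$-fixed $x'$ with $\tau(\Delta(x'))\le\varepsilon/2$. Iteration then proves the lemma.

First set $x$ to zero where $P_H\Delta(x)>1/20$. This costs at most $20\varepsilon$. So we may assume $P_H\Delta(x)\le1/20$ and $\tau(\Delta(x))\le\varepsilon$. For a frame $(v,w)$, put
$$y(v,w)=x_{v+w}\oplus x_w,\qquad b(v,w)=y(v,w)\oplus x_v.$$
Let
$$p=P_{H_1}y(e_1,e_2)=x+(1-2x)P_{H_1}\Delta(x),\qquad x'=1_{(1/2,1]}(p).$$
Then $\tau(x\oplus x')\le2\varepsilon$.

Let $j\neq l$ range over $\{3,\dots,d\}$. Let $\bar y$, $\beta$ and $\beta'$ be the averages of $y(e_1,e_j)$, $b(e_j,e_l)$ and $b(e_1+e_j,e_1+e_l)$, respectively. Note that $\beta'$ is an $H$-translate of $\beta$. Lemma 1, applied to the families $b(e_1,e_j)$ and $b(e_j,e_l)$, gives
$$\|\bar y-p\|_2,\quad\|\beta-P_H\Delta(x)\|_2,\quad\|\beta'-P_H\Delta(x)\|_2\ \le\ \sqrt\varepsilon/100.$$
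So, outside a projection of trace at most $3\varepsilon/25$, we have $|\bar y-p|\le1/20$ and $\beta,\beta'\le1/10$. The identity
$$y(e_1,e_j)\oplus y(e_1,e_l)=b(e_j,e_l)\oplus b(e_1+e_j,e_1+e_l)$$
gives $\min(\bar y,1-\bar y)\le2\bar y(1-\bar y)\le\beta+\beta'$. Hence $|\bar y-x'|\le1/5$ outside the same projection.

Put $c(v,w)=y(v,w)\oplus x'_v$. For every $j$,
$$\Delta(x')=c(e_1,e_j)\oplus c(e_2,e_1+e_j)\oplus c(e_1+e_2,e_j).$$
Averaging over $j$ bounds $\Delta(x')$ by a sum of three $H$-translates of $|\bar y-x'|$. Thus the projection $\Delta(x')$ vanishes outside a projection of trace $9\varepsilon/25\le\varepsilon/2$. ∎

**Lemma 3.** *Each $x\in\mathcal G$ extends uniquely to an $H$-equivariant additive map $\tilde x$ from $V$ to the projections of $\mathcal Z$, with $\tilde x(e_1)=x$. The formula*
$$r\cdot x=\tilde x(e_1r)=E_{12}(r)x_{e_2}\oplus x_{e_2}$$
*makes $\mathcal G$ a left $R$-module. Moreover, $x\le4P_Hx$ for every $x\in\mathcal G$.*

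*Proof.* If $v_j=0$, put $\lambda_j(v)=x_{e_j+v}\oplus x_{e_j}$. Suppose $v,v'$ both vanish in two coordinates $j\ne l$. The frames $(e_j+v,e_l+v')$ and $(e_j+v+v',e_l)$ have the same sum, so
$$\lambda_j(v)\oplus\lambda_l(v')=\lambda_j(v+v').$$
Thus $\lambda=\lambda_j$ does not depend on $j$, and it is additive on vectors supported in any two fixed coordinates. Define $\tilde x(v)=\bigoplus_p\lambda(e_pv_p)$. To check equivariance under an elementary matrix at $e_pr$, choose $j$ different from all indices involved. Uniqueness holds because $He_1$ generates $V$. The map $v\mapsto\tilde x(vr)$ is again additive and equivariant, which gives the module structure.

Let $\bar x$ be the average of $x_{e_1},\dots,x_{e_d}$, and let $s$ be their join. The average of $\tilde x$ over $\mathbb F_2^d$ is $s/2$, so $\tau(s)\le2\tau(x)$. Cauchy–Schwarz gives $\|\bar x\|_2^2\ge\tau(x)/2$. Lemma 1 then gives $\|P_Hx\|_2^2\ge\tau(x)/3$. Apply this to $zx$, where $z=1_{[0,1/4)}(P_Hx)$. We get $\tau(zx)/3\le\tau(zx)/4$, so $zx=0$ and $x\le 4P_Hx$. ∎

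The last inequality plays the role that discreteness of almost automorphisms plays in [KT].

## 4. Codes and their extension

Fix a free ultrafilter $\omega$ on $\mathbb N$. Limits and "almost all $i$" refer to $\omega$.

A *system* is a tracial algebra with an $S$-tuple $u$ of self-adjoint contractions. A sequence of systems is *asymptotic* if $\|w(u)-1\|_2\to0$ for every relator $w$. Its ultraproduct $\mathcal M$ then carries a representation $\pi$ of $G$.

Let $\mathcal Z$ be the centre of $\pi(K)'\cap\mathcal M$. The group $H$ acts on $\mathcal Z$ by conjugation, through $\mathrm{EL}_d(A)$. So Section 3 applies, and $I\cdot\mathcal G=0$. We identify a projection $x\in\mathcal Z$ with the symmetry $1-2x$, so that $\oplus$ corresponds to multiplication. Since $A^d$ is central in $K$, we have $u_0\in\mathcal G$.

For a word $w$, write $w[y]=w(u)yw(u)^*$. Fix a word $\iota$ in $S_H$ representing the transposition of $e_1$ and $e_2$. Put
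$$T_l(y)=(E_{12}(a_l)\iota)[y]\ \iota[y].$$
On $\mathcal G$ this is the action of $a_l$. Let $\kappa$ be a Kazhdan constant for $(K,S_K)$. For a contraction $y$ in a system, let $\operatorname{bad}(y)$ be the maximum of
$$\|y-y^*\|_2,\qquad\|y^2-1\|_2,\qquad\max_{s\in S_K\cup S_1}\|[y,u_s]\|_2,\qquad\|E_{21}(1)[y]-y\,\iota[y]\|_2,$$
$$\sup_{\|b\|\le1}\Big(\|[y,b]\|_2-\tfrac2\kappa\max_{s\in S_K}\|[b,u_s]\|_2\Big).$$
Its value in an ultraproduct is the limit of its values in the coordinates.

**Lemma 4.** *In $\mathcal M$, the function $\operatorname{bad}$ vanishes on $\mathcal G$, and every contraction $y$ is within $C\operatorname{bad}(y)$ of $\mathcal G$ in $2$-norm.*

*Proof.* Every $b$ is within $\kappa^{-1}\max_{s\in S_K}\|[b,u_s]\|_2$ of $\pi(K)'\cap\mathcal M$. This proves the first assertion.

For the second, take the expectation of $y$ onto $\pi(K)'\cap\mathcal M$. It commutes with all unitaries of that algebra up to $\operatorname{bad}(y)$, so it is within $\operatorname{bad}(y)$ of $\mathcal Z$. Project onto $\mathcal Z$, apply $P_{H_1}$, and take the sign of the real part. Each step moves the element by at most $C\operatorname{bad}(y)$. Now apply Lemma 2. ∎

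An *$(n,\gamma)$-code* in a system is a map $x$ from $R_n$ to contractions such that $\operatorname{bad}(x(r))\le\gamma$ for all $r$, and all of the following have $2$-norm at most $\gamma$:
$$x(1)-u_0,\qquad x(r+r')-x(r)x(r')\quad(r,r'\in R_n),$$
$$x(a_lr)-T_l(x(r))\quad(l\ge1,\ r\in R_{n-1}),\qquad x(r)-1\quad(r\in I_n).$$
We call $n$ its *depth*.

Let $Q=\prod_\omega Q_i$ be an ultraproduct of nonempty finite sets. A map $f:Q\to\mathcal M$ is *internal* if it is induced by uniformly bounded maps on the $Q_i$. If $f$ vanishes identically, these maps tend to zero uniformly in $2$-norm. So averaging over $Q_i$ gives a well-defined element $\mathbb Ef\in\mathcal M$. This average is positive and $\mathcal M$-bimodular, and it satisfies Fubini's rule. In particular, it preserves $\mathcal Z$ and commutes with the action of $H$.

For a sequence $n=(n_i)$, write $R_n=\prod_\omega R_{n_i}$, and similarly for $I_n$ and $V_n$. An *exact code* of depth $n$ is an internal map on $R_n$ satisfying the code conditions with $\gamma=0$. Equivalently, it is induced by $(n_i,\gamma_i)$-codes with $\gamma_i\to0$.

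**Lemma 5.** *Suppose the systems of an asymptotic sequence carry $(n_i,\gamma)$-codes, where $\gamma>0$. Then $\pi(G)'\cap\mathcal M$ has a central projection $z$ with $\tau(1-z)\le C\gamma^2$ and the following property. For every nonzero projection $p\le z$ commuting with $\pi(G)$, the corner $p\mathcal Mp$ has an exact code of depth $n+1$.*

*Proof.* We write elements of $\mathcal G$ as projections.

*Step 1: removing small errors.* Let $f:Q\to\mathcal G$ be internal, with all values of trace at most $\theta$. By Lemma 3, $f\le4P_Hf$ pointwise. By property (T), $P_H$ is an operator-norm limit on $L^2(\mathcal Z)$ of finite convex combinations of elements of $H$. These commute with $\mathbb E$, so $\mathbb Ef\le4P_H\mathbb Ef$. Hence there is an $H$-fixed projection $z\in\mathcal Z$ with
$$\tau(1-z)\le80\theta,\qquad z\,\mathbb Ef\le1/20.$$
Suppose in addition that the $Q_i$ are abelian groups and $f$ is additive. Averaging $f(r)\le f(r+t)+f(t)$ gives $f(r)\le2\mathbb Ef$. In this case $zf=0$.

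*Step 2: values in $\mathcal G$.* In the $i$-th system, replace each value of the code by a contraction that minimizes $\operatorname{bad}$, up to $1/i$, in the ball of radius $2C\gamma$ around that value. Here $C$ is the constant of Lemma 4. By that lemma, we obtain an internal map $x:R_n\to\mathcal G$ satisfying the code conditions up to a constant multiple of $\gamma$.

*Step 3: additivity.* Apply Step 1 to $f(r,t)=x(r)\oplus x(t)\oplus x(r+t)$, obtaining $z_1$. Put $y(r,t)=x(r+t)\oplus x(t)$ and $\bar y(r)=\mathbb E_t\,y(r,t)$. Since
$$y(r,t)\oplus y(r,t')=f(r+t,t')\oplus f(r+t',t),$$
we have $z_1\bar y(r)(1-\bar y(r))\le1/20$.

Let $g:[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,0.1]$ and to $1$ on $[0.9,1]$. Then $x'(r)=z_1g(\bar y(r))$ is an internal family of $H_1$-fixed projections, and
$$\mathbb E_t\big(x'(r)\oplus z_1y(r,t)\big)\le1/10.$$
We have the identities $\Delta(y(r,t))=0$ and $y(r,t)\oplus y(r',r+t)\oplus y(r+r',t)=0$. Averaging over $t$ shows that the projections $\Delta(x'(r))$ and $x'(r)\oplus x'(r')\oplus x'(r+r')$ are at most $3/10$. They therefore vanish. So $x'$ is additive and takes values in $\mathcal G$. Also,
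$$\tau(x'(r)\oplus z_1x(r))\le2\tau(\mathbb E_tf(r,t))\le C\gamma^2.$$

*Step 4: the remaining relations.* Consider the maps $r\mapsto x'(a_lr)\oplus a_l\cdot x'(r)$ on $R_{n-1}$, the restriction $x'|_{I_n}$, and the map $\mathbb F_2\to\mathcal G$ measuring the difference between $x'(1)$ and $u_0$. They are internal and additive, with values of trace at most $C\gamma^2$. By Step 1, they all vanish on an $H$-fixed projection $z\le z_1$ in $\mathcal Z$ with $\tau(1-z)\le C\gamma^2$. This $z$ is central in $\pi(G)'\cap\mathcal M$.

*Step 5: extension.* Each element of $R_{n+1}$ is uniquely $c+\sum_{l\ge1}a_lr_l$, with $c\in\mathbb F_2$ and $r_l\in R_n$. Define
$$x^+\Big(c+\sum_l a_lr_l\Big)=zx'(c)\oplus\bigoplus_l a_l\cdot zx'(r_l).$$
This map is internal, additive and $\mathcal G$-valued. It extends $zx'$, so $x^+(a_lr)=a_l\cdot x^+(r)$ for $r\in R_n$. It vanishes on $I_n$ and on each $a_lI_n$. For $f\in\mathcal F$ and $r\in R_{n+1-\deg f}$, we get $x^+(fr)=f\cdot x^+(r)=0$. Thus it vanishes on $I_{n+1}$.

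Finally, the centre of $p(\pi(K)'\cap\mathcal M)p$ is $p\mathcal Z$. So $px^+$ is an exact code in $p\mathcal Mp$. ∎

## 5. Codes of arbitrary depth

Lemma 5 cannot simply be iterated, because its losses would accumulate. Instead we select corners greedily, always taking one whose code is deepest. The selection is modelled on Kun's expander decomposition [Kun] and its matrix version by Alekseev, Liu and Thom [ALT], which select pieces of least size. Lemma 6 and the use of resolvent increments are adapted from those papers.

In this section $M$ is tracial and $u$ consists of symmetries. A nonzero projection $q$ defines the system $(qMq,\tau/\tau(q),quq)$. We say that $q$ *carries* a code if this system does. Call $q$ *$\varepsilon$-invariant* if
$$\partial(q)\le\varepsilon\|q\|_2\quad\text{and}\quad\tau(Dq)\le\varepsilon\tau(q).$$
Corners of $\varepsilon_i$-invariant projections form an asymptotic sequence when $\varepsilon_i\to0$.

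**Lemma 6.** *For all sufficiently small $\gamma>0$ and all $\varepsilon>0$, there is $\beta>0$ with the following property. If $q\neq0$, $\partial(q)\le\gamma\|q\|_2$ and $\tau(Dq)\le\beta\tau(q)$, then there is an $\varepsilon$-invariant $p$ with $\|p-q\|_2\le C\gamma\|q\|_2$. If $q$ carries an $(n,\gamma)$-code, then $p$ carries an $(n,C\gamma)$-code.*

*Proof.* Suppose $q_i$ are counterexamples to the first assertion, with $\beta_i\to0$. Consider the unit vector $\xi=(q_i)$ in the Hilbert ultraproduct of the spaces $L^2(M_i,\tau/\tau(q_i))$. Conjugation by any relator fixes $\xi$, so the orbit of $\xi$ spans a representation of $G$.

By property (T), for every $\varepsilon'>0$ there is a fixed convex combination $f_i$ of conjugates of $q_i$ such that, for almost all $i$,
$$\|f_i-q_i\|_2\le C\gamma\|q_i\|_2,\qquad\partial(f_i)\le\varepsilon'\|q_i\|_2.$$
Conjugates of relators are relators, so $\tau(Df_i)/\tau(q_i)\to0$. Apply (V1) on $[\frac14,\frac34]$ to obtain a spectral projection $p_i\le4f_i$. For small $\varepsilon'$ it has the required properties, a contradiction.

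For the last assertion, use $px(r)p$. Each fixed monomial in the code conditions changes by at most $C\|p-q\|_2$. In the supremum defining $\operatorname{bad}$, compare $b\in pMp$ with $qbq$. ∎

**Lemma 7.** *For projections $q_1,\dots,q_N$, put $m_j=(1+q_1+\dots+q_j)^{-1}$ and $F_j=m_{j-1}-m_j$. Then*
$$\partial(m_N)^2+\sum_j\partial(F_j)^2\le4\sum_j\partial(q_j)^2.$$

*Proof.* We use matrices over $M$, with the unnormalized trace. Let $L$ be the row $(q_1,\dots,q_N)$ and let $\tilde L=\binom{L}{1_N}$. Cholesky factorization gives $\tilde L=QT$. Here $Q$ is an isometry, $T$ and $T^{-1}$ are upper triangular, and $\|T^{-1}\|\le1$.

Let $p_j$ be the range projection of the $j$-th column of $Q$, and put $p_{N+1}=1-QQ^*$. Then $p_1+\dots+p_j$ is the range projection of the first $j$ columns of $\tilde L$. Its upper left entry is $1-m_j$. So the upper left entries of $p_1,\dots,p_{N+1}$ are $F_1,\dots,F_N,m_N$.

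Let $w=u_s$ act diagonally, and put $Z=w\tilde L-\tilde Lw$. Then
$$wQ=Q(TwT^{-1})+ZT^{-1}.$$
Since $TwT^{-1}$ is upper triangular, $\sum_{l>j}\|p_lwp_j\|_2^2\le\|Z\|_2^2$. Since $w=w^*$, it follows that
$$\sum_j\|[w,p_j]\|_2^2\le4\|Z\|_2^2=4\sum_j\|[w,q_j]\|_2^2.$$
Take upper left entries and sum over $s$. ∎

**Proposition 8.** *Let $(M_i,\tau,u)$ be a sequence with $\tau(D)\to0$, and let $n_i$ be arbitrary. Fix $0<\alpha<1/8$, and let $\gamma>0$ be sufficiently small in terms of $\alpha$. Then there are $\varepsilon_i\to0$ such that almost every $M_i$ contains finitely many $\varepsilon_i$-invariant projections $q_j$, each carrying an $(n_i,C\gamma)$-code, with*
$$\sum_j\tau(q_j)\le8/\alpha^2,\qquad\tau\Big(\big(1+\textstyle\sum_jq_j\big)^{-2}\Big)\le8\alpha.$$

*Proof.* Choose positive $\beta_i\to0$ with $\tau(D)\le\beta_i^2$. Choose $\varepsilon_i\to0$ so that Lemma 6 applies to $(\gamma,\varepsilon_i,\beta_i)$. We usually suppress the index $i$.

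*Selection.* Suppose $q_1,\dots,q_{j-1}$ have been chosen, and use the notation of Lemma 7. A *candidate of depth $\ell\le n$* is a projection $q$ that carries an $(\ell,\gamma)$-code and satisfies
$$\partial(q)\le\gamma\|q\|_2,\quad\ \tau(Dq)\le\beta\tau(q),\quad\ \tau(q)\ge\beta^{\ell+1},\quad\ \tau(m_{j-1}q)\ge\alpha\tau(q).$$
If there is no candidate, stop. Otherwise take one of maximal depth $\ell_j$, and let $q_j$ be its improvement from Lemma 6. Since the $m_j$ decrease, the depths $\ell_j$ are nonincreasing. For small $\gamma$,
$$\tau(q_j)\ge\beta^{\ell_j+1}/4,\qquad\tau(m_{j-1}q_j)\ge\tfrac\alpha2\tau(q_j).$$

With $m=m_{j-1}$ and $q=q_j$, the resolvent identity reads
$$F_j=yy^*,\qquad y=mq(1+a)^{-1/2},\qquad a=qmq.\tag{1}$$
Thus $\frac12mqm\le F_j\le mqm$, and Cauchy–Schwarz gives
$$\tfrac{\alpha^2}8\tau(q_j)\le\tau(F_j)\le\tau(q_j).\tag{2}$$
Since $\sum F_j\le1$, we have $\sum\tau(q_j)\le8/\alpha^2$. In particular, the process stops at a finite stage $N$.

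*The remainder is small.* Lemma 7 gives $\partial(m_N)\to0$. Suppose $\tau(m_N)>3\alpha$ for almost all $i$. By (V1) on $[\alpha,2\alpha]$, there is a spectral projection $q$ of $m_N$ with $\tau(q)\ge\alpha$, $m_Nq\ge\alpha q$ and $\partial(q)\to0$. Its corners form an asymptotic sequence. So $x(0)=q$, $x(1)=qu_0q$ is a code of depth $0$ with error tending to zero. Then $q$ is a candidate, a contradiction. Hence $\tau(m_N)\le3\alpha$.

Call an index $j$ *typical* if
$$\partial(F_j)^2\le\varepsilon\tau(q_j)\quad\text{and}\quad\tau(DF_j)\le\beta^{3/2}\tau(q_j).$$
By Lemma 7 and the bound $\sum\tau(DF_j)\le\beta^2$, the sum of $\tau(q_j)$ over atypical indices tends to zero.

**Claim.** *For almost all $i$, every typical $j$ with $\ell_j<n$ satisfies $\tau(m_{j-1}F_j)<2\alpha\tau(F_j)$.*

Suppose not, and choose a violating index $j=j(i)$. Write $q,F,m,\ell$ for $q_j,F_j,m_{j-1},\ell_j$. We construct a candidate of depth $\ell+1$ at stage $j$.

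Let $e_i$ be the join of $q$ and the support of $F$. By (1), $\tau(e_i)\le2\tau(q)$. Form $\mathcal N=\prod_\omega e_iM_ie_i$, with the trace normalized by $\tau(q)=1$. Let $\mathcal C$ be the commutant in $\mathcal N$ of the elements $v_s=(e_iu_se_i)$. Then $q,F\in\mathcal C$. Lemma 5, applied to $q\mathcal Nq$, gives a central projection $z$ of $q\mathcal Cq$ with $\tau(q-z)\le C\gamma^2$.

In $\mathcal N$, the elements in (1) satisfy $y^*y\le a$ and $Fq=ya(1+a)^{-1/2}$. So $Fq$, $y$ and $F$ have the same left support. The polar part $w\in\mathcal C$ of $Fq$ therefore satisfies $ww^*=\operatorname{supp}F$ and $w^*w\le q$.

Put $F'=wz(w^*Fw)w^*$. Since $z$ commutes with $w^*Fw$, this is the cut-down of $F$ by a commuting projection, and $\tau(F-F')\le C\gamma^2$. Write $m$ also for $(e_ime_i)$. By (2), for small $\gamma$,
$$\tau(mF')-\alpha\tau(F')\ge\alpha\tau(F)-C\gamma^2\ge\alpha^3/8-C\gamma^2>0.$$
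Since $F'=\int_0^1 1_{(t,1]}(F')\,dt$, there is $t>0$ such that $p=1_{(t,1]}(F')\in\mathcal C$ satisfies $\tau(mp)>\alpha\tau(p)$. In particular $p\neq0$. Also $p\le1_{(t,1]}(F)$ and $w^*pw\le z$.

Lift $p$ to projections $p_i\le1_{(t/2,1]}(F_{j(i)})$. For almost all $i$, these satisfy every requirement for a candidate of depth $\ell+1$:

- Conjugation by $w$ identifies the corner system of $p$ with that of $w^*pw$. By Lemma 5, $p_i$ carries a code of depth $\ell+1$ with error tending to zero.
- The same identification gives $(pv_sp)^2=p$. Hence $\partial(p_i)/\|p_i\|_2\to0$.
- The ratio $\tau(p_i)/\tau(q_j)$ has a positive limit. Hence $\tau(p_i)\ge\beta^{\ell+2}$, and
$$\tau(Dp_i)\le\tfrac2t\beta^{3/2}\tau(q_j)\le\beta\tau(p_i).$$
- By the choice of $p$, we have $\tau(m_{j-1}p_i)\ge\alpha\tau(p_i)$.

This contradicts the maximality of $\ell_j$ and proves the Claim.

Let $q_1,\dots,q_{j_0}$ be the selected projections of depth $n$. We have $\tau(m_{j-1}^2-m_j^2)\le2\tau(m_{j-1}F_j)$. Summing over $j>j_0$ and using the Claim gives
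$$\tau(m_{j_0}^2)\le\tau(m_N^2)+4\alpha+o(1)\le7\alpha+o(1).$$
So $q_1,\dots,q_{j_0}$ are as required. ∎

## 6. Proof of Theorem B

**Lemma 9.** *For every $\theta>0$ there is $\gamma>0$ with the following property. If $q$ is $\gamma$-invariant and carries an $(n,\gamma)$-code, then there is a representation $\rho:V_n\to U(qMq)$ such that*
$$\rho(e_1)-u_0q,\qquad\rho(sv)-u_s\rho(v)u_s\ \ (s\in S_H,\,v\in V_{n-1}),\qquad\rho(v)-q\ \ (v\in I_n^{\oplus d})$$
*all have $2$-norm at most $\theta\|q\|_2$.*

*Proof.* Take counterexamples with $\gamma_i\to0$. In the ultraproduct of the corners we get an exact code $x$. The internal map $v\mapsto\bigoplus_p x(v_p)_{e_p}$ is additive. By Lemma 3, it satisfies the three required relations exactly. Lift it to maps $\rho_0:V_{n_i}\to U(q_iM_iq_i)$. These satisfy the relations, and are multiplicative, up to errors tending uniformly to zero.

We round $\rho_0$ by a Fourier argument as in [GH]. Put $c_\chi=|\mathbb E_v\chi(v)\rho_0(v)|^2$ for $\chi\in\widehat{V_{n_i}}$. Then
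$$\sum_\chi\chi(v)c_\chi=\mathbb E_w\,\rho_0(w)^*\rho_0(w+v),$$
which is uniformly close to $\rho_0(v)$. So $(c_\chi)$ is a POVM, and $\sum\tau(c_\chi^2)\to1$ by Parseval. Take $p_\chi$ from (V2) and put $\rho(v)=\sum\chi(v)p_\chi$. Then $\mathbb E_v\|\rho(v)-\rho_0(v)\|_2\to0$. Averaging $\rho(v)=\rho(w)^*\rho(w+v)$ over $w$ makes this convergence uniform in $v$, a contradiction. ∎

For a family $(c_\chi)$ of operators, functionals or numbers indexed by $\widehat{V_n}$, put $\hat c(v)=\sum_\chi\chi(v)c_\chi$. For $s\in S_H\cup\{1\}$ and $\psi\in\widehat{V_{n-1}}$, let $c^s_\psi$ be the sum of the $c_\chi$ with $(\chi\circ s)|_{V_{n-1}}=\psi$. Thus $\widehat{c^s}(v)=\hat c(sv)$.

**Lemma 10.** *For every $\theta>0$ there is $\delta>0$ with the following property. If $\operatorname{def}(\varphi,u)<\delta$ and $n\ge1$, then $\varphi$ is a sum of positive functionals $\varphi_\chi$, $\chi\in\widehat{V_n}$, such that*
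$$\sum_\psi\|\varphi^1_\psi\circ\operatorname{Ad}u_s-\varphi^s_\psi\|\le\theta\qquad(s\in S_H),\tag3$$
$$\hat\varphi(e_1)(u_0)\ge1-\theta,\qquad\hat\varphi(v)(1)\ge1-\theta\quad(v\in I_n^{\oplus d}).\tag4$$

*Proof.* First let $\varphi=\tau$ be a faithful trace. We seek a POVM $(b_\chi)$ such that $\varphi_\chi=\tau(\,\cdot\,b_\chi)$ works. Suppose there are counterexamples with defects tending to zero. Apply Proposition 8, choosing first $\alpha$ and then $\gamma$ small. Let $\rho$ be the block diagonal sum of the representations that Lemma 9 gives on the $q_j$, and let $\Pi_\chi$ be its spectral projections. Since $\sum\tau(q_j)\le8/\alpha^2$, the errors of $\rho$ in the unnormalized $2$-norm tend to zero with $\gamma$.

Let $L$ be the row $(q_j)$, and put $m=(1+LL^*)^{-1}$ and $W=L^*m^{1/2}$. Then $W^*W=1-m$ and $\tau(m)\le\sqrt{8\alpha}$. Apply the $1$-Lipschitz function $t(1+t^2)^{-1/2}$ to $\left(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\right)$. By (V1),
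$$\|u_sW-Wu_s\|_2\le\|u_sL-Lu_s\|_2\to0.$$

Put $b_\chi=W^*\Pi_\chi W$, adding $m$ at the trivial character. By Parseval, $\sum_\psi\|u_s\Pi^1_\psi u_s-\Pi^s_\psi\|_2^2$ is small. Hence so is
$$\sum_\psi\|u_s\Pi^1_\psi Wu_s-\Pi^s_\psi W\|_2^2.$$
Cauchy–Schwarz now shows that $\sum_\psi\|u_sb^1_\psi u_s-b^s_\psi\|_1$ is at most $2\sqrt{8\alpha}$ plus a term tending to zero with $\gamma$. This gives (3). The inequalities (4) follow from $\hat b(v)=W^*\rho(v)W+m$ and the other two estimates of Lemma 9. This contradiction proves the tracial case.

In general, take $e$ from (V3), and let $\tilde u_s$ be the sign of $eu_se$ in $e\,c(M)\,e$, with $\operatorname{sign}(0)=1$. As $\operatorname{def}(\varphi,u)\to0$, both $\|\tilde u_s-u_se\|_2$ and $\operatorname{def}(\tau,\tilde u)$ tend to zero. Take a POVM $(b_\chi)$ from the tracial case, and put $\varphi_\chi(x)=\tau(xb_\chi)$ for $x\in M$. By Cauchy–Schwarz, replacing $\tilde u$ by $u$ changes the quantities in (3) and (4) by at most $2\max_s\|\tilde u_s-u_se\|_2$. ∎

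The next lemma is a standard use of property (T).

**Lemma 11.** *For every $\varepsilon>0$ there is $\theta>0$ such that the following holds for every $\ell$ and all sufficiently large $n$. Let $\mu$ be a probability measure on $\widehat{V_n}$ with $\hat\mu(e_1)\ge1-\theta$ and $\|\mu^s-\mu^1\|_1\le\theta$ for all $s\in S_H$. Then $\mu\{\chi:\chi|_{V_\ell}=1\}>1-\varepsilon$.*

*Proof.* Otherwise let $n\to\infty$ and pass to a weak limit. We get a measure $\mu$ on $\widehat V$ satisfying the same hypotheses, with $\mu(\{1\})\le1-\varepsilon$. Choose an $H$-quasi-invariant measure $\nu\gg\mu$. In the natural representation of $V\rtimes H$ on $L^2(\nu)$, the generators $e_1$ and $s\in S_H$ move $(d\mu/d\nu)^{1/2}$ by at most $\sqrt{2\theta}$. Invariant vectors are supported on the trivial character. So property (T) gives $\varepsilon\le C\theta$, which fails for small $\theta$. ∎

*Proof of Theorem B.* Put $M$ in standard form. Let $\xi$ be the vector in the positive cone representing $\varphi$, and write $x'=JxJ$. The Powers–Størmer inequality gives $\|u_su_s'\xi-\xi\|^2\le\operatorname{def}(\varphi,u)$.

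Below, $\approx$ denotes an error that tends to zero with the input errors, independently of $M$, $v$, $\ell$ and $n$. We always take $n$ large enough in terms of $\ell$ for Lemma 11 to apply.

*Part 2.* Consider the representation $\sigma(v)=\rho(v)\tilde\rho(v)'$ and the unitaries $U_s=u_s\tilde u_s'$. We have $U_s\xi\approx\xi$ and $\sigma(e_1)\xi\approx\xi$. Using adaptedness once in $M'$ and once in $M$ gives
$$\sigma(sv)\xi\approx U_s\sigma(v)U_s\xi\approx U_s\sigma(v)\xi\qquad(v\in V_{n-1}).$$
By Parseval and Cauchy–Schwarz, the spectral measure of $\xi$ for $\sigma$ satisfies the hypotheses of Lemma 11. Hence $\rho(v)\xi\approx\tilde\rho(v)'\xi$ for $v\in V_\ell$. The same argument with $\rho$ in both roles gives $\rho(v)\xi\approx\rho(v)'\xi$. Applying $J$, we conclude that $\rho(v)\xi\approx\tilde\rho(v)\xi$.

*Part 1.* We construct a representation of $V_\ell$ for a given $\ell\geq1$. Take $n$ so large that also $I\cap R_\ell\subset I_n$, and apply Lemma 10.

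For self-adjoint $x,y\in M$, put $B(x,y)=\langle xy'\xi,\xi\rangle$. This form is real and symmetric, and it is nonnegative on positive elements. For contractions, $B(x,y)\approx1$ implies $x\xi\approx y'\xi$. The commutant Radon–Nikodym theorem gives a POVM $(c_\chi)$ in $M$ with $\varphi_\chi=B(\,\cdot\,,c_\chi)$.

For two POVMs $b,c$, let $B(b,c)$ denote the matrix $(B(b_\psi,c_{\psi'}))_{\psi,\psi'}$. In $\ell^1$-norm,
$$B(c^s,c^s)\approx B(u_sc^su_s,c^1)\approx B(c^s,u_sc^1u_s)\approx B(c^1,c^1).$$
The outer steps use (3), and the middle step uses $u_su_s'\xi\approx\xi$. By (4), $\hat c(e_1)'\xi\approx u_0\xi\approx u_0'\xi$, so $B(\hat c(e_1),\hat c(e_1))\approx1$. Thus Lemma 11 applies to the image of the probability measure $B(c,c)$ under multiplication of characters.

Let $(\bar c_\chi)$ be the marginal of $c$ on $\widehat{V_\ell}$. The lemma gives $\sum B(\bar c_\chi,\bar c_\chi)\approx1$. Since $B(x,x)\le\varphi(x^2)$, (V2) and Cauchy–Schwarz give a partition of unity $(p_\chi)$ with $\sum B(p_\chi,\bar c_\chi)\approx1$. The representation $\rho=\hat p$ therefore satisfies
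$$B(\rho(v),\hat c(v))\approx1,\qquad\rho(v)\xi\approx\hat c(v)'\xi\qquad(v\in V_\ell).$$
By (4), $\rho(e_1)\xi\approx u_0\xi$, and $\rho(v)\xi\approx\xi$ for $v\in V_\ell\cap I^{\oplus d}$. For $v\in V_{\ell-1}$, (3) gives
$$B(u_s\rho(v)u_s,\hat c(sv))\approx B(\rho(v),\hat c(v))\approx1.$$
Hence $u_s\rho(v)u_s\xi\approx\hat c(sv)'\xi\approx\rho(sv)\xi$. ∎

## 7. Proof of Theorem A

### The algebra $A$

Let $X,Y\subset\mathbb N$ be disjoint recursively enumerable sets that no recursive set separates. In the recursively presented group
$$\langle z,g_0,g_1,\dots\mid g_j=1\ (j\in X),\ \ g_j=z\ (j\in Y)\rangle,$$
the element $z$ has infinite order. By Higman's theorem [Hig], this group embeds in a finitely presented group $\Lambda$, with the $g_j$ given by computable words.

Obtain $A$ from $\mathbb F_2[\Lambda]$ by adjoining a generator $b$ and the relation $b(1+z)=1$. Then $A\neq0$, because left multiplication by $1+z$ on $\mathbb F_2[\Lambda]$ is injective and so has a linear left inverse. Choose computable representatives $r_j\in R$ of $b(1+g_j)$, and put $v_j=e_1r_j$. Then
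$$v_j\in I^{\oplus d}\quad(j\in X),\qquad v_j+e_1\in I^{\oplus d}\quad(j\in Y).\tag5$$

### Countably many records suffice for one algebra

Take $\eta\le1/10$ from Theorem B(2) for $\varepsilon=1/20$. Let $n_j$ be the resulting depth for some $\ell$ with $v_j\in V_\ell$. Take $\delta\le\eta$ from Theorem B(1) for $\varepsilon=\eta/4$. Call a pair *admissible* if $\operatorname{def}(\varphi,u)<\delta$ and $|\varphi(u_0)|<1/10$.

A *reading* of $(\varphi,u)$ is a representation that is $\eta/2$-adapted to some pair $(\varphi,\tilde u)$ with $\max_s\|u_s-\tilde u_s\|_\varphi\le\eta/2$. A set $Z\subset\mathbb N$ is a *record* of $(\varphi,u)$ if, for every $j$ and every reading $\rho$ defined on $V_{n_j}$,
$$\varphi(\rho(v_j))>\tfrac23\ \Rightarrow\ j\in Z,\qquad\varphi(\rho(v_j))<\tfrac13\ \Rightarrow\ j\notin Z.$$

**Lemma 12.** *Let $N$ have separable predual. There is a countable family of sets that contains a record of every admissible pair in every subalgebra of $N$ with normal conditional expectation.*

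*Proof.* Composing states with the expectation reduces the problem to pairs in $N$. Give these pairs the second countable topology of norm convergence of states and strong convergence of tuples.

Fix an admissible $(\varphi,u)$. For each $j$, choose an $\eta/4$-adapted representation $\rho_j$ of $V_{n_j}$, and put
$$Z=\{j:\varphi(\rho_j(v_j))>1/2\}.$$
Let $(\varphi_1,u_1)$ be sufficiently close to $(\varphi,u)$; the required closeness does not depend on $j$. Each reading $\rho$ of $(\varphi_1,u_1)$ is then $\eta$-adapted to some $(\varphi,\tilde u)$ with $\max_s\|u_s-\tilde u_s\|_\varphi\le\eta$. For $\rho$ defined on $V_{n_j}$, Theorem B(2) gives
$$|\varphi_1(\rho(v_j))-\varphi(\rho_j(v_j))|<1/6.$$
So $Z$ is a record of every pair in a neighbourhood of $(\varphi,u)$. Countably many such neighbourhoods cover the admissible pairs. ∎

### Conditions

We treat $\mathfrak X$ and $\mathrm{vN}$ together, writing $M$ for the algebra at a point. Let $(\zeta_a)$ be the standard basis of $\ell^2$.

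A *condition* $\mathfrak c$ has finitely many unknowns. Each is a contraction, or a unitary representation of a specified group $\mathbb F_2^m$. Each is required to lie in $M$ or, for $\mathrm{vN}$ only, in $M'$. The condition imposes finitely many strict rational linear inequalities on real and imaginary parts of *moments*:

- For $\mathfrak X$, these are traces of \*-monomials in the unknowns and the distinguished generators.
- For $\mathrm{vN}$, these are the numbers $\langle w\zeta_a,\zeta_b\rangle$, where $w$ is a \*-monomial in the unknowns.

Let $[\mathfrak c]$ be the set of points at which $\mathfrak c$ has a solution. A *closed condition* uses non-strict inequalities instead. We need three facts.

**(F1)** *The sets $[\mathfrak c]$ are open and form a base.*

If $\tau_i\to\tau$ in $\mathfrak X$, then $M_\tau$ embeds in $\prod_\omega M_{\tau_i}$, preserving the generators. Solutions lift to the coordinates, which gives openness. Conditions without unknowns already form a base.

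For $\mathrm{vN}$ we use [HW1, Theorems 2.8 and 3.5]. They show that $M_i\to M$ exactly when every element of $M$, respectively $M'$, is a strong\* limit of a bounded sequence from $M_i$, respectively $M_i'$. Functional calculus turns such approximants into contractions or representations, which gives openness. Requiring approximants to finitely many contractions of $M$ and $M'$, on finitely many basis vectors, gives a neighbourhood base at $M$.

**(F2)** *The unsatisfiable closed conditions form a recursively enumerable set.*

The possible moment arrays lie in a compact product of squares. They are characterized by a computable list of rational linear constraints. These express normalization, positivity, contractivity and the algebraic relations, together with either traciality or commutation between the two kinds of unknowns.

Indeed, the GNS construction realizes every array satisfying these constraints. For $\mathfrak X$, assign the unknowns to unused generators. For $\mathrm{vN}$, amplify the GNS space, identify it with $\ell^2$ so as to match the finitely many $\zeta_a$ involved, and let $M$ be generated by the unknowns required to lie in $M$. By compactness, unsatisfiability is witnessed by a finite infeasible linear program.

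Call a condition *anchored* if its unknowns include an $S$-tuple $u$ of symmetries in $M$ and the following holds. At each point, every solution gives an admissible pair $(\varphi,u)$, and any two solutions satisfy $\max_s\|u_s-\tilde u_s\|_\varphi\le\eta/2$. Here $\varphi$ is the trace, or the vector state of one designated $\zeta_a$.

**(F3)** *The union of the sets $[\mathfrak c]$ with $\mathfrak c$ anchored is dense.*

Start with a solution of any condition. For $\mathfrak X$, tensor with the group von Neumann algebra $L(G)$ and assign the canonical unitaries of $S$ to unused generators. For $\mathrm{vN}$, take the direct sum with $L(G)$ acting on $\ell^2(G)$, and identify its trace vector with an unused $\zeta_a$. In both cases we obtain a pair of defect $0$ with $\varphi(u_0)=0$.

Finitely many strict inequalities now force admissibility. For $\mathrm{vN}$, add symmetries $y_s\in M'$ with $u_s\zeta_a$ close to $y_s\zeta_a$. The right regular representation supplies these, and $\|\varphi\circ\operatorname{Ad}u_s-\varphi\|\le2\|(u_s-y_s)\zeta_a\|$. Finally, require $u_s$ to be within $\eta/4$ of its assigned generator in $2$-norm, or require $u_s\zeta_a$ to be within $\eta/4$ of a suitable finitely supported rational vector. The resulting condition is anchored.

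### Every record can be avoided

**Lemma 13.** *Let $\mathfrak c$ be anchored and let $Z\subset\mathbb N$. The points at which some solution of $\mathfrak c$ has $Z$ as a record form a nowhere dense set.*

*Proof.* Otherwise, by (F1), these points are dense in $[\mathfrak c_1]$ for some satisfiable extension $\mathfrak c_1$ of $\mathfrak c$. Tighten its inequalities slightly to obtain a satisfiable closed condition $\mathfrak c_2$ implying $\mathfrak c_1$.

For $n\geq1$ with $v_j\in V_n$, extend $\mathfrak c_2$ by a representation $\rho$ of $V_n$ that is $\eta/4$-adapted to $(\varphi,u)$. Let $\mathfrak c^+_{j,n}$ require in addition that $\varphi(\rho(v_j))\ge3/4$. Let $\mathfrak c^-_{j,n}$ require instead that $\varphi(\rho(v_j))\le1/4$. These closed conditions are computable from $j$ and $n$.

Suppose $\mathfrak c^+_{j,n_j}$ is satisfiable. Relax $\mathfrak c_2$ to $\mathfrak c_1$, and relax the bounds $\eta/4$ and $3/4$ to the strict bounds $\eta/2$ and $2/3$. This defines a nonempty open subset of $[\mathfrak c_1]$. It contains a point at which some solution of $\mathfrak c$ has record $Z$. Since $\mathfrak c$ is anchored, the representation supplied by the relaxed condition is a reading of that solution. Hence $j\in Z$.

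In the same way, satisfiability of $\mathfrak c^-_{j,n_j}$ implies $j\notin Z$. So for every $j$, at least one of these two conditions is unsatisfiable.

Given $j$, use (F2) to search over all $n$ and both signs for an unsatisfiable $\mathfrak c^\pm_{j,n}$. The search halts. Accept $j$ if the condition found has sign $-$.

By Theorem B(1) and (5), every $\mathfrak c^+_{j,n}$ is satisfiable when $j\in X$. When $j\in Y$, the same theorem gives $\rho$ with $\|\rho(v_j)-u_0\|_\varphi\le\eta/2$, so every $\mathfrak c^-_{j,n}$ is satisfiable. The algorithm therefore accepts all of $X$ and rejects all of $Y$. This contradicts the choice of $X$ and $Y$. ∎

*Proof of Theorem A.* There are countably many anchored conditions. By (F1) and (F3), the sets they define have open dense union. Consider a point of this union whose algebra embeds into $N$ as in the theorem; a trace-preserving embedding always has a normal expectation. At this point some anchored condition has a solution, and that solution has a record in the countable family of Lemma 12. By Lemma 13, all such points lie in a countable union of nowhere dense sets. ∎
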